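\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\calclayout
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\La}{\Lambda}
\newcommand{\ZG}{\bZ G}
\newcommand{\QG}{\bQ G}
\newcommand{\w}{\mathbf w}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fB}{\mathfrak B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Def}{def}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The D2 problem for metacyclic groups]{The D2 problem for metacyclic groups and finite $3$-manifold groups}
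\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite metacyclic group has the D2-property, and so does every finite fundamental group of a closed $3$-manifold. In particular, Wall's D2 problem has a positive answer for all the quaternion groups $Q_{4n}$. We also give a $K$-theoretic criterion which applies to other finite groups, such as $PSL_2(p)$.
\end{abstract}

\maketitle

\section{Introduction}

Wall \cite{wall} gave homological conditions for a finite complex to have the homotopy type of a finite $n$-complex, and left the case $n=2$ open. A finite connected complex $X$ is a \emph{\textup{D2}-complex} if $H_i(\widetilde X)=0$ for $i>2$ and $H^3(X;\mathcal B)=0$ for every local system $\mathcal B$. By \cite{wall} we may, and do, assume that $\dim X\le 3$. A group $G$ has the \emph{\textup{D2}-property} if each D2-complex with fundamental group $G$ has the homotopy type of a finite $2$-complex.

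Groups without this property have recently been found \cite{openai,bbmn,ivanov}, but all of them are infinite. For $G$ finite, Hambleton \cite[Theorem A]{hambleton} proved that $X$ is simple homotopy equivalent to a $2$-complex if $\chi(X)>1-\Def(G)$, where $\Def(G)$ is the deficiency. When $\chi(X)=1-\Def(G)$ he obtained this conclusion for $X\vee S^2$, and he removed the extra sphere for the finite subgroups of $SO(3)$ \cite[Theorem B]{hambleton}.

The subgroups of $SU(2)$ are harder, because cancellation fails over their group rings. The quaternion group $Q_{4n}$ of order $4n$ is known to have the D2-property for $n\le 5$ (Johnson \cite{johnson1}; see also \cite{nicholson1}), for $n=7$ (Mannan--Popiel \cite{mp} and Nicholson \cite{nicholson1}), and for $n=6,8$ (Hofmann--Nicholson \cite{hn}). It is conjectured in \cite{hn} that this holds for all $n$. The metacyclic groups $C_p\rtimes C_q$ are treated in \cite{johnson2,es}, under arithmetic or module-theoretic hypotheses.

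We call $G$ \emph{metacyclic} if it has a cyclic normal subgroup with cyclic quotient. The extension need not split.

\begin{thma}
Let $X$ be a \textup{D2}-complex whose fundamental group $G$ is finite and metacyclic. Then there is a finite $2$-complex $L$ and a homotopy equivalence $L\to X$ with Whitehead torsion in $SK_1(\ZG)$. In particular, $G$ has the \textup{D2}-property.
\end{thma}

Here $SK_1(\ZG)$ is the kernel of $K_1(\ZG)\to K_1(\QG)$. It vanishes for $G=Q_{4n}$, and when all Sylow subgroups of $G$ are cyclic \cite[Chap.~14]{oliver}. In these cases the equivalence is simple.

\begin{thmb}
If $G$ is a finite fundamental group of a closed $3$-manifold, then $G$ has the \textup{D2}-property. This includes every finite subgroup of $SU(2)$.
\end{thmb}

The groups in Theorem B which are not metacyclic are covered by \cite{nicholson1}.

\begin{remark}
By \cite[Theorem A]{nicholson2}, the D2-property for $Q_{4n}$ with $n\ge6$ implies that $Q_{4n}$ has two balanced presentations whose complexes are not homotopy equivalent. Theorem A therefore proves the existence of such ``exotic'' presentations for all $n\ge 6$, which was also conjectured in \cite{hn}. We make no claim about the particular form of presentation proposed there.
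\end{remark}

The algebraic part of the argument works for every finite group.

\begin{thmc}
Let $K$ be a finite $2$-complex with finite fundamental group $G$. Let $J\subset\ZG$ be the two-sided ideal generated by the coordinates of the elements of $\pi_2(K)\subset C_2(\widetilde K)$. Suppose that $\chi(K)\ge2$, or that no simple factor of $\QG$ is a totally definite quaternion algebra. If $K_1(\ZG)\to K_1(\ZG/J)$ is onto, then every \textup{D2}-complex with fundamental group $G$ and Euler characteristic $\chi(K)$ is homotopy equivalent to $K$.
\end{thmc}

\begin{remark}
Section \ref{sec:alg} is a version of Browning's obstruction theory \cite{browning,gl}. The use of $K_1$ of a quotient by a Fox ideal comes from Lustig \cite{lustig}, and extends Metzler's bias invariant. The balanced presentations in Section \ref{sec:meta} are due to Wamsley \cite{wamsley} and Beyl \cite{beyl}. The main new ingredient is the family of presentations in Proposition \ref{prop:family}. Its members fill out unipotent orbits in the class set of the quaternionic factors of $\QG$, and a mixing argument shows that these orbits meet every class.
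\end{remark}

\section{Relation modules and cancellation}\label{sec:alg}

Let $G$ be a finite group. We write $\La=\ZG$ and $\La_p=\bZ_pG$, and let $I\subset \La$ be the augmentation ideal. The notation $SL_k$ refers to the kernel of the reduced norm. Matrices in $SL_k(\La)$ represent elements of $SK_1(\La)$.

Fix a surjection $F\to G$ from a finitely generated free group, with kernel $R$. Conjugation makes $M=R/[R,R]$ a left $\La$-module, and we use the same letter for a word in $R$ and its class in $M$. A \emph{generating $k$-tuple} is a column $\w\in M^k$ whose entries generate $M$. Put
$$\pi(\w)=\{\alpha\in\La^k : \alpha\w=0\},$$
and let $J(\w)$ be the two-sided ideal generated by the entries of these rows. The relators of a presentation of $G$ form such a tuple, and $\pi(\w)$ is then $\pi_2$ of the presentation complex.

To \emph{stabilize} is to add a generator $b$ mapping to $1\in G$, together with the relator $b$. This replaces $M$ by $M\oplus\La b$ and $\w$ by $(\w,b)$, and changes neither $\pi(\w)$ nor $J(\w)$.

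\begin{lemma}\label{lem:tuple}
Let $K$ be a presentation complex for $G$, and $X$ a \textup{D2}-complex with $\pi_1(X)=G$ and $\chi(X)=\chi(K)$. Stabilize $K$ sufficiently often, and let $k$ be the number of its relators. Then there is a generating $k$-tuple $\w_X$ with the following property. If a presentation complex $L$ on the same generators of $G$ has tuple $U\w_X$, with $U\in GL_k(\La)$, then there is a homotopy equivalence $L\to X$ with torsion $[U]$.
\end{lemma}

\begin{proof}
Collapse a maximal tree in $X$, and add the generators of $K$ by elementary expansions. Change the basis of the free group so that the remaining generators map to $1$. Now $X$ has the same $1$-skeleton as a stabilization of $K$, and the same map $F\to G$.

Let $C_*=C_*(\widetilde X)$. The D2-conditions make $\partial_3$ split injective, so $C_2'=C_2/\partial_3C_3$ is stably free. After further expansions, $C_2'$ has a basis for which $0\to C_3\to C_2\to C_2'\to0$ has zero torsion. Let $\w_X$ be the image of this basis in $\ker\partial_1=M$. It has length $k$, since $\chi(X)=\chi(K)$.

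Given $L$, extend the identity of the $1$-skeleton to a map $L\to X$. We may alter the map on each $2$-cell by any element of $\pi_2(X)=\ker(C_2'\to M)$, so we can arrange that $C_2(\widetilde L)\to C_2'$ has matrix $U$. Since $C_*\to(C_2'\to C_1\to C_0)$ is a simple chain equivalence, the result follows.
\end{proof}

Let $\w,\w'$ be generating $k$-tuples, and write $\w'=A\w$ and $\w=A'\w'$. The rows of $1-A'A$ lie in $\pi(\w)$. Hence $A$ is invertible modulo $J(\w)$, and it is unique modulo $J(\w)$. If $\alpha\w'=0$, then $\alpha A\in\pi(\w)$, so the entries of $\alpha$ lie in $J(\w)$. By symmetry $J(\w')=J(\w)$, and we call this ideal $J$. Define
$$\delta(\w',\w)=[A]\in K_1(\La/J).$$
Then $\delta(\w'',\w)=\delta(\w'',\w')\,\delta(\w',\w)$.

\begin{lemma}\label{lem:local}
Suppose that $\delta(\w',\w)=1$, and let $\Omega$ be $\QG$ or $\La_p$. Then $\w'=g\w$ in $\Omega\otimes_\La M$ for some $g\in SL_k(\Omega)$.
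\end{lemma}

\begin{proof}
The ring $\Omega'=M_k(\Omega)$ is semilocal, so it has stable rank one \cite{bass}: if $\mathfrak b$ is a left ideal and $\Omega'a+\mathfrak b=\Omega'$, then $a+\mathfrak b$ contains a unit. Let $\fB\subset\Omega'$ be the left ideal of matrices annihilating $\w$. By flatness, these are the matrices with rows in $\Omega\pi(\w)$. Since $1-A'A\in\fB$, we can change $A$ by an element of $\fB$ to make it invertible over $\Omega$.

The class of $A$ in $K_1(\Omega/\Omega J)$ is trivial, and elementary matrices lift. So $[A]\in K_1(\Omega)$ is represented by a matrix $Y\equiv1$ modulo $\Omega J$. Each element of $\Omega J$ is a sum of products of a row in $\Omega\pi(\w)$ and a column. Thus $Y=1+Y_1Y_2$, where $Y_1$ consists of $l$ blocks of width $k$, each with rows in $\Omega\pi(\w)$. The matrix $Z=1+Y_2Y_1\in GL_l(\Omega')$ has the same class in $K_1(\Omega)$, and $Z-1$ has entries in $\fB$.

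Write $Z^{-1}=(Z'_{ij})$, and note that $Z^{-1}-1$ also has entries in $\fB$. Since $\sum_iZ'_{li}Z_{il}=1$, some element $Z_{ll}+\tau\sum_{i<l}Z'_{li}Z_{il}$ is a unit. Row operations with the coefficients $\tau Z'_{li}\in\fB$ therefore make the corner entry a unit in $1+\fB$, and keep the entries of $Z-1$ in $\fB$. The Schur complement of the corner is again congruent to $1$ modulo $\fB$. By induction, $[A]=[C]$ for a unit $C\in1+\fB$. Take $g=AC^{-1}$.
\end{proof}

We will use the strong approximation theorem \cite[Theorem 7.12]{pr} in the following form. Let $D$ be a division algebra with centre a number field, and let $\Sigma$ be a finite set of places of the centre containing the infinite ones. If $SL_n(D)$ is non-compact at some place in $\Sigma$, then its rational points are dense in its adelic points away from $\Sigma$.

Fix $\w$, and put $\chi=1-\operatorname{rank}F+k$. Let $P$ be the stabilizer of $\w$ in $SL_k(\QG)$, regarded as an algebraic group over $\bQ$. Since $\QG$ is semisimple, $P$ is a semidirect product of a vector group and the group of automorphisms of $\bQ\otimes\pi(\w)$ of reduced norm one. The latter is a product of groups $SL_n(D)$.

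Call a simple factor of $\QG$ \emph{definite} if it is a totally definite quaternion algebra. We have $(\bQ\otimes\pi(\w))\oplus\bQ\cong(\QG)^\chi$. So a non-trivial factor $SL_n(D)$ is compact at infinity exactly when $\chi=1$ and it is $SL_1(D)$ for a definite factor $D$. Let $S$ be the product of these compact factors, and $\psi\colon P\to S$ the split projection. The rational points of $P_0=\ker\psi$ are then dense in $P_0(\bA)$, where $\bA$ is the ring of finite ad\`eles. Put
$$\widehat P=P(\bA)\cap\prod\nolimits_pSL_k(\La_p),\qquad \cK=\psi(\widehat P).$$
The subgroup $\cK$ is compact and open in $S(\bA)$.

If $\delta(\w',\w)=1$, Lemma \ref{lem:local} provides $\gamma\in SL_k(\QG)$ and $g_p\in SL_k(\La_p)$ with $\w'=\gamma\w=g_p\w$. Then $c=(\gamma^{-1}g_p)_p$ lies in $P(\bA)$. For any such choice, we say that $\w'$ \emph{represents} the double coset of $\psi(c)$ in
$$\mathcal C(\w)=S(\bQ)\backslash S(\bA)/\cK .$$

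\begin{lemma}\label{lem:global}
If $\w'$ and $\w''$ represent the same element of $\mathcal C(\w)$, then $\w''=U\w'$ for some $U\in SL_k(\La)$.
\end{lemma}

\begin{proof}
After multiplying $c'$ by elements of $P(\bQ)$ on the left and $\widehat P$ on the right, we have $c''c'^{-1}\in P_0(\bA)$. By density, this element lies in $P_0(\bQ)\,c'\widehat Pc'^{-1}$. So for the original elements, $c''=ac'\kappa$ with $a\in P(\bQ)$ and $\kappa\in\widehat P$. The rational matrix $U=\gamma''a\gamma'^{-1}$ equals $g''_p\kappa_p^{-1}g_p'^{-1}$ for every $p$. Hence $U\in SL_k(\La)$, and $U\w'=\gamma''\w=\w''$.
\end{proof}

\begin{proof}[The proof of Theorem C]
We may assume that $K$ is a presentation complex, with tuple $\w$. After enough stabilization, $\delta(\w_X,\w)$ is the image of a matrix $V\in GL_k(\La)$. The hypotheses give $S=1$. By Lemma \ref{lem:global}, $\w=UV^{-1}\w_X$ for some $U\in SL_k(\La)$, and Lemma \ref{lem:tuple} applies.
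\end{proof}

Note that if $\pi_1(X)=G$, then $H_2(X)$ is free abelian of rank $\chi(X)-1$, and it maps onto $H_2(G)$. So $\chi(X)\ge1$, and equality forces $H_2(G)=0$.

\begin{corollary}
For each prime $p\ge5$, the group $PSL_2(p)$ has the \textup{D2}-property.
\end{corollary}

\begin{proof}
Here $H_2(G)=\bZ/2$, so $\chi(X)\ge2$. Sunday \cite{sunday} gives a presentation with two generators and three relators, one of which is $x^p$ for a generator $x\neq1$. Let $K$ be its complex. The relation $(x-1)\cdot x^p=0$ in $M$ shows that $x-1\in J$, and so $I\subset J$ because $G$ is simple. The Hurewicz image has index two in $H_2(K)=\bZ$, which is a direct summand of the cellular chain group. Hence $\La/J=\bZ/2$ and $K_1(\La/J)=1$. After adding a $2$-sphere to $K$ we have $J=\La$. Theorem C applies in both cases.
\end{proof}

\section{Presentations of metacyclic groups}\label{sec:meta}

Let $G$ be generated by $x$ and $y$, where $\la x\ra$ is normal, of order $m$ and index $q$. Choose $r\ge2$ with $yxy^{-1}=x^r$. The letter $t$ will denote an integer with $y^q=x^t$ in $G$, so it may be changed by multiples of $m$. Then $G$ is presented by the relators
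$$\xi=x^m,\qquad \eta_t=y^qx^{-t},\qquad\theta=yxy^{-1}x^{-r}.$$
Put $\Sigma_j=(X^j-1)/(X-1)$, evaluated at $X=x^r$. If $j'\equiv rj\pmod m$, then expanding $yx^jy^{-1}=(\theta x^r)^j$ gives
\begin{equation}\label{eq:basic}
yx^jy^{-1}x^{-j'}=\Sigma_j\,\theta+\tfrac{rj-j'}{m}\,\xi\quad\text{in }M.
\end{equation}
Since $x$ commutes with $\xi$, and $y$ commutes with $\eta_tx^t$, we obtain
\begin{equation}\label{eq:rels}
(x-1)\xi=0,\qquad (y-r)\xi=\Sigma_m\theta,\qquad(1-y)\eta_t=\Sigma_t\theta+\tfrac{t(r-1)}m\,\xi .
\end{equation}

\begin{proposition}\label{prop:chi2}
Theorem A holds when $\chi(X)\ge2$.
\end{proposition}

\begin{proof}
Let $\w$ be $(\xi,\eta_t,\theta)$, followed by $\chi(X)-2$ trivial relators. By \eqref{eq:rels}, $J$ contains $x-1$ and $y-1$, so $\La/J$ is a quotient of $\bZ$. Therefore $\delta(\w_X,\w)$ is represented by an integer $a$, which we may choose prime to $r^q-1$. The relators $\eta_t$ and $\theta$ imply $x^{r^q-1}=1$. So we can replace $\xi$ by $x^{ma}$ and still have a presentation of $G$. Its tuple $\w'$ satisfies $\delta(\w_X,\w')=1$. Since $S=1$, Lemmas \ref{lem:global} and \ref{lem:tuple} finish the proof.
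\end{proof}

From now on we assume that $H_2(G)=0$. Let $d=\gcd(r-1,m)$. Choose $u>0$ prime to $m$ with $u(r-1)\equiv d\pmod m$, and put $v=u+d$. Then $v\equiv ur\pmod m$ and $\gcd(u,v)=1$. Define
$$\omega=yx^uy^{-1}x^{-v},\qquad G_t=\la x,y\mid\omega,\eta_t\ra,\qquad\mu=v^q-u^q .$$

We will use an elementary fact several times. \emph{If $z$ has finite order, and $z^i$ is conjugate to $z^j$ with $i,j$ coprime, then the order of $z$ is prime to $ij$.} This follows by comparing the orders of $z^i$ and $z^j$.

In $G_t$ we have $x^\mu=1$ and $x^{td}=1$, because $y^q=x^t$ commutes with both generators. Hence $\la x\ra$ is normal, and the kernel of $G_t\to G$ is $\la x^m\ra$. We call $t$ \emph{admissible} if this kernel is trivial. In that case we write $\w_t=(\omega,\eta_t)$.

\begin{lemma}[Wamsley, Beyl]
An admissible $t$ exists.
\end{lemma}

\begin{proof}
Since $m\mid td$, we can write $t=(m/d)t'$, and $t'$ may be changed by multiples of $d$. Choose $t'$ prime to every prime which divides $\mu$ but not $d$. The order of $x^m$ in $G_t$ divides $\mu$ and $t'$, so any prime $\ell$ dividing it must divide $d$. Then $G_t/\la x^{m\ell}\ra$ is an extension of $G$ by $\bZ/\ell$. It is central, because $u\equiv v\not\equiv 0\pmod\ell$. Its kernel lies in the commutator subgroup, because $x^d=yx^uy^{-1}x^{-u}$. This contradicts $H_2(G)=0$.
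\end{proof}

Fix an admissible $t$, and write $\eta=\eta_t$ and $J=J(\w_t)$.

\begin{lemma}\label{lem:ann}
We have $(x-1)I\eta\subset\La\omega$, and hence $(x-1)I\subset J$.
\end{lemma}

\begin{proof}
Take $(j,j')=(u,v)$ in \eqref{eq:basic} and multiply by $x^r-1$. This gives $(x^{ru}-1)\theta\in\La\omega$. As $ru$ is prime to $m$, the element $x$ fixes both $\xi$ and $\theta$ in $M/\La\omega$. Since $\la x\ra$ is normal, $x$ fixes the whole submodule they generate there. Finally, $\eta$ is central in $\la x,y\mid\xi,\theta\ra$, so $I\eta\subset\La\xi+\La\theta$.
\end{proof}

\begin{proposition}\label{prop:K1}
Every element of $K_1(\La/J)$ has the form $\pm g\cdot\delta(\w_{t'},\w_t)$, with $g\in G$ and $t'$ admissible.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:ann}, the ideal generated by $x-1$ in $\La/J$ is $\bZ(x-1)$, and its square is zero. Let $B$ be the quotient by this ideal. It is a commutative ring generated by $y$. The kernel of $K_1(\La/J)\to K_1(B)$ is generated by the units $1+i(x-1)=x^i$, so it is enough to work in $K_1(B)$.

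The $B$-module $M_B=B\otimes_\La M$ is free on $\omega$ and $\eta$. Define $\beta\in B$ by $\xi\wedge\omega=\beta\,(\eta\wedge\omega)$, and put $z=\xi\wedge\theta$. In $M_B$ each $\Sigma_j$ acts as $j$. The second relation in \eqref{eq:rels} gives $mz=0$ and $yz=rz$. Equation \eqref{eq:basic} gives $\xi\wedge\omega=uz$ and $\theta\wedge\omega\in\bZ z$. The third relation in \eqref{eq:rels} now gives $(y-1)\,\eta\wedge\omega\in\bZ z=\bZ uz$. Thus
$$m\beta=0,\qquad y\beta=r\beta,\qquad y-1\in\bZ\beta .$$
The complex of our balanced presentation has $H_2=0$, so $J\subset I$ and $B/(y-1)=\bZ$. It follows that $(y-1)B=\bZ\beta$. This ideal is cyclic, of some order $n$ dividing $m$.

Modulo its nilradical, $B$ is a product of $\bZ$ and finite fields. Hence $K_1(B)=B^\times$, and every unit has the form $\pm(1-j\beta)$. Now $\eta_{t+mj}=\eta-j\xi$ in $M$, and the pair $(\omega,\eta-j\xi)$ has determinant $1-j\beta$ with respect to $(\omega,\eta)$. Given a unit $1-j\beta$, we may change $j$ modulo $n$ so that it is divisible by every prime which divides $\mu$ but not $n$. It remains to show that $t+mj$ is then admissible.

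If not, the kernel $\la x^m\ra\subset G_{t+mj}$ has a quotient $V$ of prime order $\ell\mid\mu$. This is a quotient module of $M$, in which $\omega$ and $\eta-j\xi$ vanish. If $\ell\nmid n$, then $\ell\mid j$, so $\eta$ vanishes as well and $V=0$. If $\ell\mid n$, then $\ell\mid m$, and $x,y$ act on $V$ as $1,r$. So $V\cong\bZ\beta/\ell\bZ\beta$ is a $B$-module, and hence a quotient of $M_B$. But $\omega$ and $\eta-j\xi$ form a basis of $M_B$, so again $V=0$. Both cases are contradictory.
\end{proof}

\section{The quaternionic factors}

We keep the notation above, with $t$ any admissible integer. Our aim is to represent every element of $\mathcal C(\w_t)$ by a presentation.

\begin{proposition}\label{prop:family}
Let $s\ge1$, put $f=(s(s+1))^{v^{q+1}+v}$, and let $e$ be a multiple of $(s+1)^d-s^d$. Then $b=1$ in the group
$$E=\big\la\, x,y,b\ \big|\ yx^uy^{-1}=x^v,\ \ y^qx^{-t}=yb^{ef}y^{-1}b^f,\ \ xb^sx^{-1}=b^{s+1}\,\big\ra .$$
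Consequently this is a presentation of $G$.
\end{proposition}

\begin{proof}
Put $\rho=(s+1)/s$ and $b_1=yby^{-1}$. For $l\ge0$ we have
$$x^lb^nx^{-l}=b^{n\rho^l}\qquad\text{and}\qquad x^{vl}b_1^nx^{-vl}=b_1^{n\rho^{ul}},$$
provided that $n$ is divisible by $s^l$ in the first formula, and by $s^{ul}$ in the second. The exponent in $f$ is large enough for each use of these formulas below.

\smallskip
\emph{Step 1: $b$ has finite order.} Let $i=u^qv$ and $j=v^{q+1}$, so $i<j$. By the first relation, $\eta=y^qx^{-t}$ conjugates $x^i$ to $x^j$. Since $\eta=b_1^{ef}b^f$, we get $b^fx^ib^{-f}=b_1^{-ef}x^jb_1^{ef}$. This can be rewritten as
\begin{equation}\label{eq:key}
b_1^{e_1}=b^{f_1}x^{i-j},\qquad e_1=ef(\rho^{uv^q}-1),\quad f_1=f(1-\rho^i).
\end{equation}
Conjugate \eqref{eq:key} by $x^v$, and multiply on the right by the inverse of \eqref{eq:key}. The result is
$$b_1^{e_1(\rho^u-1)}=b^{f_2},\qquad f_2=f_1(\rho^v-1)\ne0 .$$
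So $b^{f_2}$ commutes with $b$ and with $b_1$. By \eqref{eq:key} it commutes with $x^{j-i}$. Hence $b^{f_2(\rho^{j-i}-1)}=1$, and this exponent is non-zero.

\smallskip
\emph{Step 2: $\la b\ra$ is normal.} The order of $b$ is prime to $s(s+1)$. So $x$ normalizes $\la b\ra$, acting by $\rho$, and both $f$ and $\rho-1=1/s$ are units modulo the order of $b$. Let $T=\la b,x\ra$. Its commutator subgroup is $\la b\ra$.

By \eqref{eq:key}, $b^{f_1}x^{i-j}$ has finite order. Hence $T/\la b\ra$ is finite, and so is $T$. The order of $x$ is therefore prime to $uv$, so $y$ normalizes $\la x\ra$, and $yTy^{-1}=\la b_1,x\ra$. The word $\eta$ in $x$ and $y$ also normalizes $\la x\ra$. Thus
$$b^{f(1-\rho)}x=b^fxb^{-f}\in b_1^{-ef}\la x\ra b_1^{ef}\subset yTy^{-1}.$$
It follows that $T\subset yTy^{-1}$, and equality holds because $T$ is finite. So $y$ normalizes $T$, and therefore its commutator subgroup $\la b\ra$.

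\smallskip
\emph{Step 3: $b=1$.} The commutator $x^d=yx^uy^{-1}x^{-u}$ acts trivially on the normal cyclic subgroup $\la b\ra$. So the order of $b$ divides $(s+1)^d-s^d$, and hence divides $e$. Thus $\eta=b^f$, and $b^f$ normalizes $\la x\ra$. This gives $b^{f(1-\rho)}\in\la x\ra$, so $b\in\la x\ra$. The third relation now reads $b^s=b^{s+1}$.
\end{proof}

The next lemma is a weak form of the minimality of the horocycle flow, proved by Margulis's thickening argument. Write $N(a)=\left(\begin{smallmatrix}1&0\\a&1\end{smallmatrix}\right)$.

\begin{lemma}\label{lem:horo}
If $\Delta$ is a cocompact lattice in $H=SL_2(\bQ_p)$, then $H=\Delta\cdot N(\bQ_p)\cdot SL_2(\bZ_p)$.
\end{lemma}

\begin{proof}
Let $H_0=SL_2(\bZ_p)$, let $H_1\subset H_0$ be the principal congruence subgroup of level $p$, and let $z=\diag(p^{-1},p)$. The space $\Delta\backslash H$ is a finite union of open $H_1$-orbits. By the Howe--Moore theorem \cite{hm}, right translation by $z$ is mixing on $\Delta\backslash H$. So for some $j>0$, the translate by $z^j$ of each orbit meets every orbit. This means that $\Delta gH_1z^jH_0=H$ for all $g\in H$.

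Each element of $H_1$ is a product of an element of $N(p\bZ_p)$ and an upper triangular matrix $h\in H_1$, and $z^{-j}hz^j\in H_0$. Thus $H_1z^jH_0=N(p\bZ_p)z^jH_0$. Now take $g=z^{-j}$.
\end{proof}

\begin{proposition}\label{prop:classes}
Let $\w=(\omega,\eta,b,\dots)$ be obtained from $\w_t$ by stabilizing at least once. Every element of $\mathcal C(\w)$ is represented by the tuple of a stabilization of one of the presentations in Proposition \ref{prop:family}.
\end{proposition}

\begin{proof}
\emph{Step 1: the definite factors.} The image of $G$ in a definite factor $D$ is a non-abelian group of unit quaternions. So $x$ is not central in $D$, and $y$ normalizes $\bQ(x)$ without centralizing it. This forces $yxy^{-1}=x^{-1}$ and $y^2=-1$ in $D$. Hence $D=D_n$ is determined by the order $n\ge3$ of $x$ in $D$, and its centre is $\bQ(x+x^{-1})$. Let $\cN$ be the set of orders which occur, so that $S=\prod_{n\in\cN}SL_1(D_n)$.

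Choose distinct primes $p_n\equiv1\pmod{|G|}$ for $n\in\cN$, and roots of unity $\zeta_n\in\bZ_{p_n}$ of order $n$. For $p=p_n$, the ring $\La_p$ is a product of matrix rings over $\bZ_p$. The group $S(\bQ_p)$ has one factor $SL_2(\bQ_p)$ for each pair $\{\zeta,\zeta^{-1}\}$ of roots of unity with order in $\cN$. The corresponding factor $\cO=M_2(\bZ_p)$ of $\La_p$ is given by
$$x\mapsto\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix},\qquad y\mapsto\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
We call the factor with $\zeta=\zeta_n$ at $p=p_n$ \emph{distinguished}.

We have $(x-1)^2\eta\in\La\omega$, and $x-1$ is a unit in $D_n$ and in $\cO$. So the $\eta$-coordinate maps the $D_n$-part of $\bQ\otimes\pi(\w)$ onto $D_n$, and the $\cO$-part of $\bZ_p\otimes\pi(\w)$ onto $\cO$. These parts have rank one, so the maps are isomorphisms. In this coordinate, $A\in P$ acts by right multiplication by $\psi(A)$. Also $\bZ_p\otimes\pi(\w)$ is a direct summand of $\La_p^k$. Hence $\cK$ contains the subgroup $SL_2(\bZ_p)$ of each factor at each $p=p_n$.

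\smallskip
\emph{Step 2: unipotent representatives.} Choose a compact open subgroup of $\cK$ of the form $\prod_n(SL_2(\bZ_{p_n})\times\cK_n)$. Here $SL_2(\bZ_{p_n})$ lies in the distinguished factor, and $\cK_n$ is a compact open subgroup of $SL_1(D_n)$ over the remaining finite places. By strong approximation, the finite adelic points of $SL_1(D_n)$ form the set $SL_1(D_n)\cdot SL_2(\bQ_{p_n})\cdot\cK_n$. Since $D_n$ is a totally definite division algebra, $SL_1(D_n)\cap\cK_n$ is a cocompact lattice in $SL_2(\bQ_{p_n})$.

By Lemma \ref{lem:horo}, a given double coset in $\mathcal C(\w)$ therefore contains an element with components $N(a_n)$ in the distinguished factors, and $1$ elsewhere.

\smallskip
\emph{Step 3: the parameters.} Choose $h\ge1$ with $p_n^ha_n\in\bZ_{p_n}$ for all $n$. Then choose $s\ge1$ with
$$m\mid s,\qquad s(\zeta_n-1)\equiv1\pmod{p_n^h}\quad(n\in\cN).$$
Since $s+1\equiv s\zeta_n$, the integer $f$ of Proposition \ref{prop:family} is prime to each $p_n$. Put
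$$\lambda=s+1-sx,\qquad\nu=(s+1)^m-s^m .$$
Then $\lambda$ is invertible in $\QG$, and $\nu\lambda^{-1}\in\La$. In the distinguished factor at $p=p_n$ we have $\lambda=\diag(\lambda_1,\lambda_2)$, where $0\ne\lambda_1\in p^h\bZ_p$ and $\lambda_2$ is a unit. In the other factors $\cO$ at $p$, the element $\lambda$ is a unit, since $\zeta^{\pm1}\not\equiv\zeta_n\pmod p$.

Let $\nu'$ be the largest divisor of $\nu$ prime to all the $p_n$. By the Chinese remainder theorem, there is a multiple $e$ of $\nu'$ with
\begin{equation}\label{eq:e}
e\lambda_2/\lambda_1\equiv a_n\pmod{\bZ_{p_n}}\qquad(n\in\cN).
\end{equation}
As $x^d$ generates the commutator subgroup of $G$, we have $\zeta_n^d\ne1$. So the divisor $(s+1)^d-s^d$ of $\nu$ is prime to each $p_n$, and it divides $e$. Proposition \ref{prop:family} now gives a presentation of $G$, whose stabilized tuple is
$$\w'=(\omega,\ \eta-f(1+ey)b,\ \lambda b,\dots).$$

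\smallskip
\emph{Step 4: a rational matrix taking $\w$ to $\w'$.} Let $\mathfrak a$ be the ideal generated by $(x-1)^2$ in the commutative ring $\bZ\la x\ra$. By Lemma \ref{lem:ann}, $\mathfrak a\eta\subset\La\omega$ and $\mathfrak a\subset J$. Since $m(x-1)\in\mathfrak a$ and $m\mid s$, we have $\lambda\equiv1\pmod{\mathfrak a}$. In particular, $\delta(\w',\w)=[\lambda]=1$.

Modulo $\lambda$ we have $s(x-1)\equiv1$ and $s+1\equiv sx$. So $s(s+1)$ has inverse $(x-1)^2x^{-1}$ modulo $\lambda$. Hence there are $\sigma\in\mathfrak a$ and $\tau\in\bZ\la x\ra$ with
$$\tau\lambda+f\sigma=1,$$
and necessarily $\tau\equiv1\pmod{\mathfrak a}$. For suitable entries $*\in\La$, the matrix
$$U=\begin{pmatrix}1&0&0\\ *&\tau&-f\\ *&\sigma&\lambda\end{pmatrix}\oplus 1\ \in SL_k(\La)$$
takes $\w$ to $(\omega,\eta-fb,\lambda b,\dots)$. Let $\gamma_1$ be the elementary matrix with $(2,3)$-entry $-fey\lambda^{-1}$, and put $\gamma=\gamma_1U\in SL_k(\QG)$. Then $\w'=\gamma\w$.

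Since $\nu'\mid e$, the matrix $\gamma$ lies in $SL_k(\La_p)$ for every prime $p$ other than the $p_n$. At those primes we take $g_p=\gamma$, so that $c_p=1$. For $p=p_n$ we take $g_p$ from Lemma \ref{lem:local}.

\smallskip
\emph{Step 5: the class of $\w'$.} Let $p=p_n$, and work in one factor $\cO$. From $\w'=g_p\w$ and $c_p=\gamma^{-1}g_p$ we get
$$(\bZ_p\otimes\pi(\w'))\,\gamma=(\bZ_p\otimes\pi(\w))\,c_p^{-1}.$$
The $\eta$-coordinates of the right side form the lattice $\cO\psi(c_p)^{-1}$.

An element $\alpha=(\alpha_1,\alpha_2,\alpha_3,0,\dots)$ of $\bZ_p\otimes\pi(\w')$ is a solution of
$$\alpha_1\omega+\alpha_2\eta=0,\qquad\alpha_3\lambda=\alpha_2f(1+ey).$$
By Step 1, the first equation can be solved for any $\alpha_2\in\cO$. We have $\alpha\gamma_1=(\alpha_1,\alpha_2,\alpha_2f\lambda^{-1},0,\dots)$. So the $\eta$-coordinate of $\alpha\gamma$ is $\alpha_2(\tau+f\lambda^{-1}\sigma)=\alpha_2\lambda^{-1}$. Since $f$ is a unit at $p$,
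$$\cO\psi(c_p)^{-1}=\{\alpha_2\in\cO:\alpha_2(1+ey)\in\cO\lambda\}\cdot\lambda^{-1}.$$

If the factor is not distinguished, the right side is $\cO$, and the component of $\psi(c_p)$ lies in $SL_2(\bZ_p)$. In the distinguished factor, the condition on a row $(z_1,z_2)$ of $\alpha_2$ is $z_1+ez_2\in\lambda_1\bZ_p$. Such rows are spanned by $(\lambda_1,0)$ and $(-e,1)$. After multiplication by $\lambda^{-1}$, they are spanned by $(1,0)$ and $(-e\lambda_2/\lambda_1,1)$. By \eqref{eq:e}, we obtain $\cO\psi(c_p)^{-1}=\cO N(-a_n)$, so this component of $\psi(c_p)$ lies in $N(a_n)SL_2(\bZ_p)$. Thus $\w'$ represents the given double coset.
\end{proof}

\begin{proof}[The proof of Theorem A]
By Proposition \ref{prop:chi2} we may assume that $\chi(X)=1$, and then $H_2(G)=0$. Apply Lemma \ref{lem:tuple} to one of the balanced presentations $G_t=G$, stabilized at least once. By Proposition \ref{prop:K1}, we can multiply an entry of $\w_X$ by some $\pm g$ and change the admissible integer $t$, so that $\delta(\w_X,\w)=1$. Here $\w$ is the stabilization of $\w_t$. The change in $\w_X$ has no effect on Whitehead torsion.

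Now $\w_X$ represents an element of $\mathcal C(\w)$. By Proposition \ref{prop:classes}, the same element is represented by the tuple $\w'$ of a presentation complex $L$. Lemma \ref{lem:global} gives $\w'=U\w_X$ with $U\in SL_k(\La)$. Lemma \ref{lem:tuple} then provides a homotopy equivalence $L\to X$ with torsion $[U]\in SK_1(\La)$.
\end{proof}

\begin{proof}[The proof of Theorem B]
By Perelman's theorem \cite{mt}, $G$ is a subgroup of $SO(4)$ acting freely on $S^3$. These groups are listed in \cite[Theorem 2]{milnor}. Each is the product of a cyclic group and a group $G_0$ of coprime order, where $G_0$ is one of the following:
\begin{enumerate}
\item trivial, a quaternion group, or a group $C_{2l+1}\rtimes C_{2^j}$;
\item a group $Q_8\rtimes C_{3^j}$, or the binary octahedral or icosahedral group.
\end{enumerate}
In the first case $G$ is metacyclic, and Theorem A applies.

Nicholson \cite[Corollary B]{nicholson1} proved the D2-property for a group with $4$-periodic cohomology, provided that it has a balanced presentation and at most two one-dimensional quaternionic representations. The groups in the second case satisfy the last condition, by the list in \cite[\S1]{nicholson1}. A Heegaard splitting supplies the balanced presentation.
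\end{proof}

\section{The problem for other finite groups}

We have not decided whether every finite group has the D2-property. Section \ref{sec:alg} divides this question into three parts.

First, the least Euler characteristic of a D2-complex must be attained by a presentation. This is the question of whether $1-\Def(G)$ equals Swan's invariant $\mu_2(G)$ (see \cite{swan} and \cite[\S1]{hambleton}), and it is closely related to the relation gap problem for finite groups. Second, presentations must realize all values of $\delta$, modulo the image of $K_1(\ZG)$. Third, when $\chi=1$ they must realize the classes in $\mathcal C(\w)$.

Our solution of the third part uses the cyclic normal subgroup in an essential way. Proposition \ref{prop:family} needs a relator which conjugates a power of $x$ to a power of $x$, and Proposition \ref{prop:classes} needs $x$ to generate a maximal subfield of every definite factor. The method does not cover Milnor's groups $Q(8a,b,c)$ in general, although these have $4$-periodic cohomology. We also leave open whether the equivalence in Theorem A can be chosen to be simple when $SK_1(\ZG)\ne0$.

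\end{document}
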